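\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\newcommand{\psd}{\succeq}
\newcommand{\nsd}{\preceq}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\interior}{\operatorname{int}}

\title{A Kadison--Singer theorem for all convex cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a proper convex cone with a logarithmically homogeneous self-concordant barrier $\phi$, and let $x_1,\ldots,x_m\in K$ sum to an interior point $e$. Suppose that each term is small, in the sense that $-D\phi(e)[x_j]\leq\alpha$. This paper shows that the terms can be split into two groups, each with sum between $(\frac12-C\sqrt{\alpha})e$ and $(\frac12+C\sqrt{\alpha})e$ in the order of $K$. The constant $C$ is absolute: it depends on neither the dimension, the barrier parameter, nor the number of terms. This extends the Kadison--Singer theorem of Marcus, Spielman, and Srivastava, and Br\"and\'en's version for hyperbolicity cones, to every proper cone and every such barrier. The order $\sqrt{\alpha}$ is optimal.

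More generally, any fractional basis of a matroid on the terms is an average of bases that each approximate the fractional sum to the same accuracy. Consequences include linear-sized sparsifiers with weights fixed in advance, and integrality gap bounds for covering conic programs. The proof is topological. It combines a Morse index bound for a potential built from the barrier with the Knaster--Kuratowski--Mazurkiewicz lemma.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Marcus, Spielman, and Srivastava~\cite{mss} solved the Kadison--Singer problem by proving a conjecture of Weaver~\cite{weaver} about splitting sums of positive semidefinite matrices. We state their theorem for summands of arbitrary rank, a form due to Cohen~\cite{cohen} and Br\"and\'en~\cite{branden}.

\begin{theorem}
\label{thm:mss}
Let $X_1,\ldots,X_m$ be positive semidefinite matrices with $\sum_j X_j=I$ and $\tr(X_j)\leq\alpha$ for all $j$. Then there is a set $S\subseteq[m]$ such that
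\[ \Big\|\sum_{j\in S}X_j-\tfrac12 I\Big\|\leq\sqrt{2\alpha}+\alpha. \]
\end{theorem}

In the sparsification theorem of Batson, Spielman, and Srivastava~\cite{bss}, one is free to choose a weight for each term. In Theorem~\ref{thm:mss} each term must be kept whole or discarded, and yet the error does not depend on the dimension. Linear-sized sparsifiers can be recovered by applying it repeatedly.

Saunderson~\cite{saunderson} began the study of sparsification with respect to the order $\nsd_K$ of a general proper (closed, pointed, full-dimensional, convex) cone $K$, where $x\nsd_K y$ means $y-x\in K$. Errors relative to a point $e\in\interior(K)$ are measured by the norm
\[ |u|_e=\min\{t\geq0\;:\;-te\nsd_K u\nsd_K te\}. \]
The weighted theory is now known to extend in full: if $K$ has a self-concordant barrier with parameter $\nu$, then sums in $K$ have $\epsilon$-sparsifiers with $O(\nu/\epsilon^2)$ terms (see Section~\ref{sec:related}). This paper asks whether Theorem~\ref{thm:mss} extends as well. To pose the question we need a trace, and a barrier supplies one.

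\begin{definition}
Let $\phi$ be a logarithmically homogeneous self-concordant barrier for a proper cone $K$. The \emph{trace of $x$ at $e\in\interior(K)$} is $\tr_e(x)=-D\phi(e)[x]$.
\end{definition}

For $\phi=-\log\det$ we have $\tr_E(X)=\tr(E^{-1}X)$, the leverage score of $X$. For the barrier $-\log h$ of a hyperbolic polynomial $h$, the trace is the sum of the hyperbolic eigenvalues.

\subsection{Contributions}

The main result is that Theorem~\ref{thm:mss} holds, up to the constant, for every cone and every barrier. Throughout, $K$ is a proper cone with a $\nu$-logarithmically homogeneous self-concordant barrier $\phi$, the point $e$ lies in $\interior(K)$, and $C\geq1$ is one absolute constant. Every proper cone has such a barrier~\cite{nn}.

\begin{theorem}
\label{thm:partition}
Let $x_1,\ldots,x_m\in K$ satisfy $\sum_jx_j=e$ and $\tr_e(x_j)\leq\alpha$ for all $j$. For every positive integer $r\leq1/\alpha$ there is a partition $[m]=S_1\cup\cdots\cup S_r$ such that
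\[ \frac{1-C\sqrt{r\alpha}}{r}\,e\;\nsd_K\;\sum_{j\in S_k}x_j\;\nsd_K\;\frac{1+C\sqrt{r\alpha}}{r}\,e\qquad\text{for all $k\in[r]$}. \]
\end{theorem}

The barrier parameter does not appear in the bound. The theorem covers, for example, duals of hyperbolicity cones, products of exponential cones, and the quantum relative entropy cone with the barrier of~\cite{fs}. The last two are not semialgebraic, so they cannot be lifted to any hyperbolicity cone. Section~\ref{sec:examples} shows that the order $\sqrt{\alpha}$ is optimal, and that the trace cannot be replaced by $|\cdot|_e$, even at the price of a factor $\log\nu$.

Theorem~\ref{thm:partition} is a special case of a rounding theorem, in which the marginals are prescribed and the chosen set obeys a matroid constraint.

\begin{theorem}
\label{thm:main}
Let $x_1,\ldots,x_m\in K$ satisfy $\tr_e(x_j)\leq\alpha$ for all $j$, where $0<\alpha\leq1$. Let $p$ be a point in the base polytope of a matroid on $[m]$, and suppose that $\sum_jp_jx_j\nsd_K e$. Then there is a random basis $B$ such that $\Pr[j\in B]=p_j$ for all $j$ and, with probability one,
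\begin{equation}
\label{eq:main}
\Big|\sum_{j\in B}x_j-\sum_{j=1}^mp_jx_j\Big|_e\leq C\sqrt{\alpha}.
\end{equation}
\end{theorem}

Section~\ref{sec:further} deduces sparsifiers of size $O(\nu/\epsilon^2)$ whose weights are exactly the importance sampling weights, a dual form of Br\"and\'en's theorem, and a rounding result for covering conic programs. These are all existence results, and we have not tried to make $C$ small.

We now outline the proof. A partial coloring argument makes most coordinates of $p$ integral at a cost of $O(\sqrt{\alpha})$. However, the few terms left over may carry all of the mass in some direction, so the next round may cost just as much. We control the leftover terms by moving a second vector $u\in[0,1]^m$, started at $(\frac34,\ldots,\frac34)$, together with the vector $s$ that is being rounded. Call an index $j$ \emph{settled} if $s_j\in\{0,1\}$ or $u_j=1$. If every index is settled, then the leftover terms sum to at most $\sum_ju_jx_j$, which is about three quarters of the original sum. The costs of successive rounds then decay geometrically.

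It remains to settle all indices at once. If no index in a set $S$ is settled, then the pair $(s,u)$ has at least $5|S|/4$ free directions that involve $S$. A suitable potential is concave along more than $|S|$ of them. This is enough to push a whole $(|S|-1)$-dimensional family of pairs into the region where \emph{some} index of $S$ is settled. We do this on each face of a simplex. The Knaster--Kuratowski--Mazurkiewicz (KKM) lemma then gives a single pair at which \emph{every} index is settled.

\subsection{Related work}
\label{sec:related}

Saunderson~\cite{saunderson} gave sparsifiers with $O(\nu^2/\epsilon^2)$ terms for general cones, and with $O(\nu/\epsilon^2)$ terms under an extra condition on the third derivative of the barrier. Liu removed that condition and allowed exact linear constraints on the weights; see Friedland~\cite[Section~3]{friedland} for an account of Liu's theorem and a refinement of it. In these results the weights are chosen by the construction, so they do not give partitions.

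Br\"and\'en~\cite{branden} extended Theorem~\ref{thm:mss} to hyperbolicity cones, and this is the closest predecessor of Theorem~\ref{thm:partition}. For matrices, Akemann and Weaver~\cite{aw} considered arbitrary fractional weights, and Kyng, Luh, and Song~\cite{kls} proved a bound in terms of the variance. Anari and Oveis Gharan~\cite{aog} treated strongly Rayleigh measures, and Song and Zhang~\cite{sz} gave hyperbolic versions of the last two results. Harvey and Olver~\cite{ho} rounded matrix sums over general matroids, with a loss that grows with the dimension.

Several recent proofs of the matrix theorem avoid interlacing polynomials. They include the algorithms of Ezeunala and Jiang~\cite{ej}, Kathuria~\cite{kathuria2,kathuria3}, and Jadbabaie, Saberi, and Sra~\cite{jss}, and the small-ball argument of Akbas and Sra~\cite{as}. Dai and Kosov~\cite{dk} proved a selection theorem of the same type for $L_p$ norms with $p\leq2$. To our knowledge, no bound independent of $\nu$ and $m$ was previously available for general self-concordant barriers. The passage to arbitrary cones is the contribution of this paper.

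Several ingredients of the proof have earlier sources. Partial coloring was used for sparsification by Reis and Rothvoss~\cite{rr} and by Lau, Wang, and Zhou~\cite{lwz}. Friedland~\cite{friedland} obtains partial colorings in cones by minimizing two barriers minus a quadratic, and our potential has the same general shape. Building a map face by face from connectivity bounds, and then applying a Sperner-type lemma, is the method behind the topological Hall theorem of Aharoni and Haxell~\cite{ah} and Meshulam~\cite{meshulam}. Deducing connectivity from a lower bound on the index is classical in Morse theory~\cite[\S22]{milnor}. Rounding one binary digit at a time follows Lov\'asz, Spencer, and Vesztergombi~\cite{lsv}.

\section{Preliminaries}
\label{sec:prelim}

We write $\one$ for the all-ones vector, $\one_S$ for the indicator vector of a set $S$, and $\one_j$ for the $j$th unit vector. The Euclidean norm is $\|\cdot\|$, and $t_+=\max\{t,0\}$. The domain $\dom f$ of a function $f$ is the set on which it is finite. The \emph{direction space} of a convex set is the linear space parallel to its affine hull.

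\subsection{Self-concordant barriers}

A \emph{$\nu$-logarithmically homogeneous self-concordant barrier} for $K$ is a convex $C^3$ function $\phi$ on $\interior(K)$ that tends to $+\infty$ at the boundary and satisfies
\[ |D^3\phi(y)[u,u,u]|\leq2D^2\phi(y)[u,u]^{3/2}\quad\text{and}\quad\phi(ty)=\phi(y)-\nu\log t \]
for all $y\in\interior(K)$, all $u$, and all $t>0$. We set $\phi=+\infty$ outside $\interior(K)$, which makes $\phi$ lower semicontinuous. The following facts are standard; see \cite[Theorems 5.1.5, 5.1.14, and 5.4.3]{nesterov} or \cite[Section 2.3]{saunderson}.

\begin{lemma}
\label{lem:barrier}
Let $y\in\interior(K)$.
\begin{itemize}
\item[(i)] We have $\tr_y(y)=\nu$, and $\tr_{ty}=t^{-1}\tr_y$ for $t>0$.
\item[(ii)] If $x\in K$ then $|x|_y\leq D^2\phi(y)[x,x]^{1/2}\leq\tr_y(x)$.
\end{itemize}
\end{lemma}

\subsection{Base polytopes}

A \emph{base polytope} is the convex hull of the vectors $\one_B$, where $B$ ranges over the bases of a matroid.

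\begin{lemma}
\label{lem:matroid}
Let $P\subseteq[0,1]^m$ be a base polytope.
\begin{itemize}
\item[(i)] Every non-empty face of $P$ is a base polytope. It remains one after deleting coordinates that are constant on it.
\item[(ii)] There is a partition of $[m]$ into classes such that the direction space of $P$ consists of the vectors that sum to zero on each class. If $0<s_j<1$ for some $s\in P$, then the class of $j$ has at least two elements.
\item[(iii)] If $N$ is a positive integer and $a\in\ZZ^m$, then $(NP-a)\cap[0,1]^m$ is empty or is a base polytope.
\end{itemize}
\end{lemma}
\begin{proof}
A polytope with vertices in $\{0,1\}^m$ is a base polytope exactly when each of its edges is parallel to some $\one_i-\one_j$~\cite{ggms}. This gives (i). The edges of a polytope span its direction space, so in (ii) we may take the connected components of the graph formed by these pairs $\{i,j\}$. A coordinate in a singleton class is constant on $P$, and hence equals $0$ or $1$.

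For (iii), $NP$ is the base polyhedron of an integer-valued submodular function. Such polyhedra are closed under integer translations and non-empty intersections with integer boxes, and those contained in $[0,1]^m$ are base polytopes of matroids~\cite[Chapter II]{fujishige}.
\end{proof}

\subsection{The KKM lemma}

For a non-empty set $S\subseteq[m]$, let $\Delta_S$ be the convex hull of $\{\one_j:j\in S\}$.

\begin{theorem}[\cite{kkm}]
\label{thm:kkm}
Let $Y_1,\ldots,Y_m$ be closed subsets of $\Delta_{[m]}$ such that $\Delta_S\subseteq\bigcup_{j\in S}Y_j$ for every non-empty $S\subseteq[m]$. Then $Y_1\cap\cdots\cap Y_m\neq\emptyset$.
\end{theorem}

\section{Rounding potentials}
\label{sec:potential}

This section extracts from the barrier the one object that the topological argument needs. It is a convex function that can have large curvature along many coordinates only where its value is large.

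\begin{definition}
\label{def:potential}
A \emph{rounding potential} is a convex function $G:\RR^m\to[0,\infty]$ such that
\begin{itemize}
\item[(a)] $G(0)=0$, the sublevel sets of $G$ are closed, $\dom G$ is open, and $G$ is $C^2$ on $\dom G$;
\item[(b)] for each $w\in\dom G$, at most $G(w)/1280$ indices $j$ satisfy $\partial_j^2G(w)>1$.
\end{itemize}
The indices in (b) are called \emph{heavy} at $w$.
\end{definition}

The barrier need not have property (b) as it stands. We obtain it by allowing a small multiple of each $x_j$ to be added to the argument of the barrier, at a price.

\begin{proposition}
\label{prop:potential}
Let $\alpha,M>0$, and let $x_1,\ldots,x_m\in K$ satisfy $\tr_e(x_j)\leq\alpha$ and $\sum_jx_j\nsd_KMe$. Then there is a rounding potential $G$ such that
\[ \Big|\sum_jw_jx_j\Big|_e\leq500\sqrt{\alpha M}\qquad\text{for all $w\in\dom G$}. \]
\end{proposition}
\begin{proof}
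Put $\theta=250\sqrt{\alpha M}$, $z=\theta e$, $\mu=\alpha/\theta$, and $\rho=\theta/M$. Then $\tr_z(x_j)\leq\mu$ and $\mu/\rho=1/62500$. Let $\omega(\tau)=-\log(1-\tau^2)$ for $|\tau|<1$, and $\omega(\tau)=+\infty$ otherwise. For $w,t\in\RR^m$ write $y=z+\sum_j(w_j+\rho t_j)x_j$, and define
\[ F(w,t)=\phi(y)-\phi(z)-D\phi(z)[y-z]+\rho\mu\sum_j\omega(t_j),\qquad f(w)=\inf_tF(w,t). \]
The first three terms of $F$ have a non-negative sum, because $\phi$ is convex. Thus $F$ is non-negative, convex, lower semicontinuous, and $C^2$ on its open domain, and $F(0,0)=0$. Its sublevel sets are closed subsets of $\RR^m\times[-1,1]^m$. It follows that the infimum is attained and that $f$ has closed sublevel sets. Also $f$ is non-negative and convex, $f(0)=0$, and $\dom f$ is open, being a projection of $\dom F$.

The Hessian of $F$ in $t$ is positive definite. For $w\in\dom f$ the minimizer $t(w)$ is therefore unique, and it is a $C^1$ function of $w$ by the implicit function theorem. Since $\nabla f(w)=\nabla_wF(w,t(w))$, the function $f$ is $C^2$.

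Fix $w\in\dom f$, let $t=t(w)$, and let $y$ be as above. The function $F(\cdot,t)$ is at least $f$, with equality at $w$. By Lemma~\ref{lem:barrier}(ii),
\[ \partial_j^2f(w)\leq D^2\phi(y)[x_j,x_j]\leq\tr_y(x_j)^2. \]
The equation $\partial F/\partial t_j=0$ says that
\[ \tr_y(x_j)=\tr_z(x_j)+\mu\,\omega'(t_j). \]
If $t_j\leq1/2$ then $\omega'(t_j)\leq4/3$, so $0\leq\tr_y(x_j)\leq7\mu/3$ and $\partial_j^2f(w)\leq6\mu^2$. Each index with $t_j>1/2$ contributes at least $\rho\mu\log(4/3)>\rho\mu/4$ to $f(w)$. Hence $\partial_j^2f(w)>6\mu^2$ for at most $4f(w)/(\rho\mu)$ indices.

Now let $G(w)=(f(w)+f(-w))/(12\mu^2)$. This function satisfies (a). The number of heavy indices at $w$ is at most
\[ \frac{4(f(w)+f(-w))}{\rho\mu}=\frac{48\mu}{\rho}\,G(w)\leq\frac{G(w)}{1280}, \]
so it satisfies (b). Finally, if $f(w)<\infty$ then $y\in K$ and $t_j\leq1$ for all $j$, so
\[ -\sum_jw_jx_j\nsd_Kz+\rho\sum_jx_j\nsd_K2\theta e. \]
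For $w\in\dom G$ this applies to both $w$ and $-w$.
\end{proof}

Near the origin there are no heavy indices, which gives the following estimate.

\begin{lemma}
\label{lem:small}
If $G$ is a rounding potential and $\|w\|_1\leq50$, then $G(w)\leq\|w\|_1^2/2$.
\end{lemma}
\begin{proof}
Let $g(t)=G(tw)$, so that $g(0)=g'(0)=0$. Let $t^*>0$ be the supremum of the $t\in[0,1]$ with $g(t)<1280$. For $0\leq t<t^*$, convexity gives $g(t)<1280$, so no index is heavy at $tw$. A positive semidefinite matrix with diagonal entries at most one has all its entries in $[-1,1]$. Therefore $g''(t)\leq\|w\|_1^2$ and $g(t)\leq\|w\|_1^2/2\leq1250$ on $[0,t^*)$. This bound on $g$ also holds at $t^*$, since sublevel sets are closed. As $G$ is continuous on its open domain, $t^*=1$.
\end{proof}

\section{Rounding with respect to convex cones}
\label{sec:rounding}

This section derives Theorems~\ref{thm:partition} and~\ref{thm:main} from the following proposition, which says that all indices can be settled at once. Its proof occupies Section~\ref{sec:topology}.

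\begin{proposition}
\label{prop:settle}
Let $G$ be a rounding potential on $\RR^m$, let $P$ be a base polytope, let $p\in P\cap(0,1)^m$, and let $c\in\RR^m$. Then there are $s\in P$ and $u\in[0,1]^m$ such that
\begin{itemize}
\item[(i)] $s-p\in\dom G$ and $u-\frac34\one\in\dom G$;
\item[(ii)] $\langle c,s\rangle=\langle c,p\rangle$;
\item[(iii)] for every $j\in[m]$, either $s_j\in\{0,1\}$ or $u_j=1$.
\end{itemize}
\end{proposition}

Iterating it gives a complete rounding, with an error that depends on the unweighted sum of the terms with fractional coefficients. Write $U(p)=\{j:p_j\notin\ZZ\}$.

\begin{lemma}
\label{lem:iterate}
Let $\alpha,M>0$, and let $x_1,\ldots,x_m\in K$ satisfy $\tr_e(x_j)\leq\alpha$. Let $p$ be a point of a base polytope $P$ with $\sum_{j\in U(p)}x_j\nsd_KMe$. For each $c\in\RR^m$ there is a vertex $\hat p$ of $P$ such that
\[ \langle c,\hat p\rangle\leq\langle c,p\rangle\quad\text{and}\quad\Big|\sum_j(\hat p_j-p_j)x_j\Big|_e\leq12000\sqrt{\alpha M}. \]
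\end{lemma}
\begin{proof}
Let $M_i=(7/8)^iM$. Starting from $p^0=p$, we construct points $p^i\in P$ with $\langle c,p^i\rangle=\langle c,p\rangle$ and $\sum_{j\in U(p^i)}x_j\nsd_KM_ie$. Given $p^i$, put $U=U(p^i)$. Let $Q$ be the face of $P$ consisting of the points that agree with $p^i$ outside $U$.

Suppose first that $U\neq\emptyset$ and $M_i\geq4000^2\alpha$, so that $500\sqrt{\alpha M_i}\leq M_i/8$. Regard $Q$ as a base polytope in $\RR^U$. Apply Proposition~\ref{prop:settle} to the restrictions of $p^i$ and $c$, using the potential that Proposition~\ref{prop:potential} provides for $(x_j)_{j\in U}$ and $M_i$. Let $p^{i+1}\in Q$ be the point given by $s$. This step changes the weighted sum by at most $500\sqrt{\alpha M_i}$ in the norm $|\cdot|_e$. Every $j\in U(p^{i+1})$ has $u_j=1$, so
\[ \sum_{j\in U(p^{i+1})}x_j\;\nsd_K\;\sum_{j\in U}u_jx_j\;\nsd_K\;\frac34\sum_{j\in U}x_j+500\sqrt{\alpha M_i}\,e\;\nsd_K\;M_{i+1}e. \]

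Otherwise we stop, and take $\hat p$ to be a vertex of $Q$ that minimizes $\langle c,\cdot\rangle$. If $U=\emptyset$ this changes nothing. If $M_i<4000^2\alpha$ it changes the sum by at most $M_i\leq4000\sqrt{\alpha M}$, because each coordinate in $U$ moves by at most one.

The process stops, since $M_i\to0$. As $\sum_{i\geq0}(7/8)^{i/2}<16$, the total change is at most $(500\cdot16+4000)\sqrt{\alpha M}$.
\end{proof}

To pass from the unweighted sum to the weighted sum $\sum_jp_jx_j$, we round one binary digit at a time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be the base polytope. We must show that $p$ lies in the convex hull of the vectors $\one_B$ for which \eqref{eq:main} holds. By the separating hyperplane theorem, it suffices to find, for each $c\in\RR^m$, one such basis with $\langle c,\one_B\rangle\leq\langle c,p\rangle$.

Choose a positive integer $N$ with $2^{-N}m\leq1$. For $k=N,N-1,\ldots,0$ we construct points $p^k\in P\cap2^{-k}\ZZ^m$ with $\langle c,p^k\rangle\leq\langle c,p\rangle$. Write $E_k=|\sum_j(p^k_j-p_j)x_j|_e$.

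By Lemma~\ref{lem:matroid}(iii), the polytope $2^NP\cap(\lfloor2^Np\rfloor+[0,1]^m)$ has integer vertices. It contains $2^Np$. Let $2^Np^N$ be a vertex of it that minimizes $\langle c,\cdot\rangle$. Since $|x_j|_e\leq\alpha$, we have $E_N\leq2^{-N}m\alpha\leq\sqrt{\alpha}$.

Given $p^k$ with $k\geq1$, put $q=2^{k-1}p^k$. Every non-integer coordinate of $q$ is at least $1/2$, so
\[ \sum_{j\in U(q)}x_j\nsd_K2\sum_jq_jx_j\nsd_K2^k(1+E_k)e. \]
Apply Lemma~\ref{lem:iterate} to the point $q-\lfloor q\rfloor$ of the base polytope $(2^{k-1}P-\lfloor q\rfloor)\cap[0,1]^m$. Call the resulting vertex $\hat q$, and set $p^{k-1}=2^{1-k}(\lfloor q\rfloor+\hat q)$. Then $\langle c,p^{k-1}\rangle\leq\langle c,p^k\rangle$ and
\[ E_{k-1}\leq E_k+24000\cdot2^{-k/2}\sqrt{\alpha(1+E_k)}. \]

Let $E=\max_kE_k$. Summing over $k$ gives $E\leq C_0\sqrt{\alpha(1+E)}$ with $C_0=60000$. Since $\alpha\leq1$, this forces $E\leq C_0^2+1$. Therefore $E\leq C\sqrt{\alpha}$ with $C=C_0(C_0^2+2)^{1/2}$. The integer point $p^0\in P$ is the indicator vector of the required basis.
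\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Work in the cone $K^r$, with the barrier $\sum_k\phi(y_k)$ and the interior point $\bar e=(e/r,\ldots,e/r)$. For $(j,k)\in[m]\times[r]$, let $\bar x_{jk}$ have $x_j$ in position $k$ and zero elsewhere. Then $\tr_{\bar e}(\bar x_{jk})\leq r\alpha\leq1$ and $\sum_{j,k}r^{-1}\bar x_{jk}=\bar e$. Apply Theorem~\ref{thm:main}, with $p_{jk}=1/r$, to the matroid whose bases contain exactly one pair $(j,k)$ for each $j$. For any basis $B$ satisfying~\eqref{eq:main}, take $S_k=\{j:(j,k)\in B\}$.
\end{proof}

\section{Settling all indices at once}
\label{sec:topology}

This section proves Proposition~\ref{prop:settle}; cones play no part in it. Section~\ref{sec:deform} gives a general tool for deforming families of points. Sections~\ref{sec:sublevel} and~\ref{sec:index} define the sets in which the deformations take place and verify the hypothesis of the tool. Section~\ref{sec:kkm} applies the KKM lemma.

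\subsection{Deformations along directions of negative curvature}
\label{sec:deform}

\begin{lemma}
\label{lem:select}
Let $Z\subseteq\RR^k$ be compact. Let $A(\lambda)$, for $\lambda\in Z$, be a continuous family of symmetric matrices, each with at least $k+1$ negative eigenvalues. Then there is a continuous family of unit vectors $\xi(\lambda)$ with $\xi(\lambda)^\intercal A(\lambda)\xi(\lambda)<0$ for all $\lambda\in Z$.
\end{lemma}
\begin{proof}
By compactness there is $\eta>0$ such that each $A(\lambda)$ has $k+1$ eigenvalues that are at most $-3\eta$. Approximating $A+\eta I$ uniformly, we find a symmetric matrix $A'(\lambda)$ with polynomial entries such that $A\nsd A'\nsd A+2\eta I$ on $Z$. Let $W(\lambda)$ be obtained from $-A'(\lambda)$ by setting its negative eigenvalues to zero. This is the Euclidean projection of $-A'(\lambda)$ onto the positive semidefinite cone, so $W$ is Lipschitz on $Z$. Each $W(\lambda)$ has $k+1$ eigenvalues that are at least $\eta$.

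Call a vector $g$ in the unit ball \emph{bad} if $W(\lambda)g=0$ for some $\lambda\in Z$. For small $t>0$, cover $Z$ by $O(t^{-k})$ balls of radius $t$ with centers in $Z$. A bad vector satisfies $\|W(\lambda_0)g\|=O(t)$ at one of the centers $\lambda_0$. For each center, this confines $g$ to a set of volume $O(t^{k+1})$. The bad vectors thus have measure $O(t)$ for every small $t$, and so have measure zero.

Choose $g$ in the unit ball that is not bad, and put $\xi=Wg/\|Wg\|$. This vector lies in the span of the eigenvectors of $A'$ with negative eigenvalues. Hence $\xi^\intercal A\xi\leq\xi^\intercal A'\xi<0$.
\end{proof}

\begin{lemma}[Deformation]
\label{lem:deform}
Let $\Omega$ be an open convex subset of a Euclidean space, and let $a,b\in\RR$. Let $\Psi:\Omega\to\RR$ be a $C^2$ function for which $\{\Psi\leq a\}$ is compact, and let $d:\Omega\to\RR$ be $C^1$ and concave. Suppose that whenever $\Psi(v)<a$ and $d(v)\geq b$, there is a subspace of dimension $k+3$ on which $D^2\Psi(v)[\xi,\xi]\leq-\|\xi\|^2$.

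Let $\Delta$ be a $k$-dimensional simplex and let $\sigma:\Delta\to\{\Psi<a\}$ be continuous. Then there is a continuous map $\sigma':\Delta\to\{\Psi<a\}$ such that $d\circ\sigma'\leq b+2$ everywhere, and $\sigma'=\sigma$ wherever $d\circ\sigma\leq b$.
\end{lemma}
\begin{proof}
Let $R\geq1$ bound the operator norm of $\nabla^2\Psi$ on $\{\Psi\leq a\}$. By compactness there is $h>0$ with the following property. For each $v$ with $\Psi(v)\leq a$, the closed ball of radius $h$ about $v$ lies in $\Omega$, and on this ball $\nabla^2\Psi$ is within $1/4$ of $\nabla^2\Psi(v)$ in operator norm. Choose an integer $T$, and then $\eta>0$, such that
\[ Th^2/8>a-\min\Psi\qquad\text{and}\qquad Th\eta<\min\{1,\;a-\max(\Psi\circ\sigma)\}. \]

Starting from $\sigma_0=\sigma$, we construct continuous maps $\sigma_1,\ldots,\sigma_T$ with
\begin{equation}
\label{eq:invariant}
\Psi\circ\sigma_i\leq\max(\Psi\circ\sigma)+ih\eta<a.
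\end{equation}
Given $\sigma_i$, let $Z=\{\lambda\in\Delta:d(\sigma_i(\lambda))\geq b\}$. For $\lambda\in Z$, evaluate at $v=\sigma_i(\lambda)$ the matrix
\[ A(\lambda)=\nabla^2\Psi+\tfrac12I+R\eta^{-2}\big(\nabla\Psi\,\nabla\Psi^\intercal+\nabla d\,\nabla d^\intercal\big). \]
It is negative definite on the vectors in the given subspace that are orthogonal to both gradients. So it has at least $k+1$ negative eigenvalues. Lemma~\ref{lem:select} gives a continuous unit vector field $\xi$ on $Z$ with $\xi^\intercal A\xi<0$. This inequality implies that
\[ D^2\Psi(v)[\xi,\xi]\leq-\tfrac12,\qquad|\langle\nabla\Psi(v),\xi\rangle|\leq\eta,\qquad|\langle\nabla d(v),\xi\rangle|\leq\eta. \]
Let $\chi_i=\min\{1,(d\circ\sigma_i-b)_+\}$. Set $\sigma_{i+1}=\sigma_i+h\chi_i\xi$ on $Z$, and $\sigma_{i+1}=\sigma_i$ elsewhere. This map is continuous, because $\chi_i$ vanishes where $d\circ\sigma_i\leq b$. Taylor's theorem and the concavity of $d$ give
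\begin{equation}
\label{eq:step}
\Psi\circ\sigma_{i+1}\leq\Psi\circ\sigma_i+h\eta-h^2\chi_i^2/8\qquad\text{and}\qquad d\circ\sigma_{i+1}\leq d\circ\sigma_i+h\eta.
\end{equation}
In particular, \eqref{eq:invariant} holds for $i+1$.

Take $\sigma'=\sigma_T$. A point with $d(\sigma(\lambda))\leq b$ is never moved. Suppose that $d(\sigma_T(\lambda))>b+2$ for some $\lambda$. The second inequality in~\eqref{eq:step} gives $d(\sigma_i(\lambda))>b+1$, and hence $\chi_i(\lambda)=1$, for all $i<T$. The first inequality then gives $\Psi(\sigma_T(\lambda))<a-Th^2/8<\min\Psi$, which is impossible.
\end{proof}

\subsection{A nested family of star-shaped sets}
\label{sec:sublevel}

For the rest of Section~\ref{sec:topology}, let $G$, $P$, $p$, and $c$ be as in Proposition~\ref{prop:settle}. Replacing $P$ by its smallest face containing $p$, we may assume that $p\in\relint(P)$. Let
\[ \Pi=P\times[0,1]^m\qquad\text{and}\qquad v^0=(p,\tfrac34\one)\in\relint(\Pi). \]
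Points of $\Pi$ are written $v=(s,u)$. On $\relint(\Pi)$, all coordinates lie in $(0,1)$.

We first settle the indices approximately, and then pass to a limit. Fix $\delta>0$ small enough that
\begin{equation}
\label{eq:delta}
(128\delta m)^{1/3}+\delta m<\tfrac14\qquad\text{and}\qquad\delta\exp(2m)\leq1.
\end{equation}

We keep the deformations inside $\relint(\Pi)$ with a weak logarithmic barrier. Let $\ell_1,\ell_2,\ldots$ be affine functions, one for each facet of $\Pi$, that vanish on that facet and are positive on $\relint(\Pi)$. Normalize them so that $\ell_i(v^0)=1$, and put
\[ \beta(v)=\sum_i\big(\ell_i(v)-1-\log\ell_i(v)\big)\geq0. \]
There is $\delta'>0$ such that for every $v\in\Pi$ there is a point $\bar v\in\Pi$ with
\begin{equation}
\label{eq:nearface}
\|v-\bar v\|_\infty<\delta,\qquad\text{and}\qquad\ell_i(\bar v)=0\ \text{ whenever }\ \ell_i(v)<\delta'.
\end{equation}
If not, there would be a sequence of counterexamples $v$ with $\delta'\to0$. Along a subsequence the points converge and the set $\{i:\ell_i(v)<\delta'\}$ is constant. The limit is then a valid $\bar v$ for all late terms, a contradiction. Choose $\kappa>0$ so small that
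\begin{equation}
\label{eq:kappa}
\kappa\sum_i\|\nabla\ell_i\|^2\leq(\delta')^2,\qquad\text{and}\qquad\kappa\beta\leq1\ \text{ on }\ \{p\}\times[\tfrac34,1-\delta]^m.
\end{equation}

For $v\in\relint(\Pi)$ define
\[ \Phi(v)=G(s-p)+G(u-\tfrac34\one)+\kappa\beta(v)+\frac1\delta\langle c,s-p\rangle^2+\frac1\delta\Big(\frac{3m}{4}-\sum_ju_j\Big)_+^3, \]
and set $\Phi=+\infty$ elsewhere. Each term is non-negative and convex, and vanishes at $v^0$. The function $\Phi$ has compact sublevel sets. Its domain is open in the affine hull of $\Pi$, and it is $C^2$ there. For non-empty $S\subseteq[m]$, define
\begin{align*}
q_S(v)&=\sum_{j\in S}\big((s_j-p_j)^2+(u_j-\tfrac34)^2\big),&
\Omega_S&=\{v\in\dom\Phi\;:\;u_j=\tfrac34\text{ for all }j\notin S\},\\
\Psi_S(v)&=\Phi(v)-32\,q_S(v),&
X_S&=\{v\in\Omega_S\;:\;\Psi_S(v)<64|S|\}.
\end{align*}
The set $\Omega_S$ is convex and relatively open, and the restriction of $\Psi_S$ to it has compact sublevel sets. Since $0\leq q_S\leq2|S|$ on $\Pi$,
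\begin{equation}
\label{eq:phibound}
\Phi<128|S|\quad\text{on $X_S$}.
\end{equation}

\begin{lemma}
\label{lem:star}
Each $X_S$ is star-shaped about $v^0$. If $\emptyset\neq T\subseteq S$ then $X_T\subseteq X_S$.
\end{lemma}
\begin{proof}
We have $\Psi_S(v^0)=0$. For $v\in X_S$ and $0<t\leq1$, the convexity of $\Phi$ gives
\begin{align*}
\Psi_S(v^0+t(v-v^0))&\leq t\Phi(v)-32t^2q_S(v)=t\Psi_S(v)+32t(1-t)q_S(v)\\
&<64t|S|+64(1-t)|S|=64|S|.
\end{align*}
The second claim holds because $\Omega_T\subseteq\Omega_S$ and $\Psi_S\leq\Psi_T$.
\end{proof}

To measure how far indices are from being settled, put
\[ \pi_j(v)=s_j(1-s_j)(1-u_j)\qquad\text{and}\qquad d_S(v)=\sum_{j\in S}\log\pi_j(v). \]
On $\relint(\Pi)$ the function $d_S$ is smooth and concave, and $d_S\leq d_T$ whenever $T\subseteq S$.

\subsection{The index bound}
\label{sec:index}

\begin{lemma}
\label{lem:index}
Suppose that $|S|\geq80$, $v\in X_S$, and $d_S(v)\geq\log\delta$. Then the direction space of $\Omega_S$ has a subspace of dimension $|S|+2$ on which $D^2\Psi_S(v)[\xi,\xi]\leq-\|\xi\|^2$.
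\end{lemma}
\begin{proof}
Let $n=|S|$, and let $\bar v=(\bar s,\bar u)$ be as in~\eqref{eq:nearface}. For $j\in S$, each of $s_j$, $1-s_j$, and $1-u_j$ is at least $\delta$. Hence $0<\bar s_j<1$ and $\bar u_j<1$. We first find a large subspace $L$ parallel to the smallest face of $\Pi$ containing $\bar v$.

\emph{Directions in $s$.} Apply Lemma~\ref{lem:matroid}(ii) to the smallest face of $P$ containing $\bar s$. For each class $I$ with $|I\cap S|\geq2$, take all vectors supported on $I\cap S$ that sum to zero. For each class with $I\cap S=\{j\}$, pick $j'\in I\setminus S$ and take the multiples of $\one_j-\one_{j'}$. Such a $j'$ exists because $0<\bar s_j<1$. Each class contributes at least $|I\cap S|/2$ dimensions, for a total of at least $n/2$.

\emph{Directions in $u$.} By~\eqref{eq:phibound}, the last term of $\Phi$ is less than $128m$. Since $u_j=3/4$ outside $S$, condition~\eqref{eq:delta} gives
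\[ \sum_{j\in S}\bar u_j\geq\frac{3n}{4}-(128\delta m)^{1/3}-\delta m>\frac{3n-1}{4}. \]
The number of $j\in S$ with $0<\bar u_j<1$ is therefore an integer greater than $(3n-1)/4$, so it is at least $3n/4$. Take the corresponding coordinate directions.

Let $L$ be the span of all these directions. It lies in the direction space of $\Omega_S$, and $\dim L\geq5n/4$. Its vectors are supported on a common set $J$ of at most $3n$ of the $2m$ coordinates. Let $\xi_S$ denote the restriction of $\xi$ to the coordinates $s_j$ and $u_j$ with $j\in S$. By construction $\|\xi\|^2\leq2\|\xi_S\|^2$ on $L$, so
\begin{equation}
\label{eq:qcurv}
D^2q_S(v)[\xi,\xi]=2\|\xi_S\|^2\geq\|\xi\|^2\qquad\text{for $\xi\in L$}.
\end{equation}
If $\ell_i(v)<\delta'$ then $\ell_i$ vanishes on the smallest face containing $\bar v$, so it is constant along $L$. By~\eqref{eq:kappa},
\begin{equation}
\label{eq:bcurv}
\kappa D^2\beta(v)[\xi,\xi]=\kappa\sum_i\frac{\langle\nabla\ell_i,\xi\rangle^2}{\ell_i(v)^2}\leq\|\xi\|^2\qquad\text{for $\xi\in L$}.
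\end{equation}

\emph{Removing directions of large curvature.} Let $H$ be the Hessian at $v$ of $G(s-p)+G(u-\frac34\one)$, a positive semidefinite $2m\times2m$ matrix. We impose three groups of linear conditions on $\xi\in L$.
\begin{itemize}
\item We require $\xi$ to vanish on every coordinate whose diagonal entry in $H$ exceeds one. By Definition~\ref{def:potential}(b) and~\eqref{eq:phibound}, there are at most $\Phi(v)/1280\leq n/10$ of these.
\item The principal submatrix of $H$ on the remaining coordinates of $J$ has trace at most $3n$. So at most $n/10$ of its eigenvalues exceed $30$. We require $\xi$ to be orthogonal to the corresponding eigenvectors.
\item We require $\xi$ to be orthogonal to $(c,0)$ and $(0,\one)$. The last two terms of $\Phi$ are then constant along $\xi$.
\end{itemize}
The resulting subspace has dimension at least $5n/4-n/5-2\geq n+2$, since $n\geq80$. On it we have $\xi^\intercal H\xi\leq30\|\xi\|^2$. Together with~\eqref{eq:qcurv} and~\eqref{eq:bcurv}, this gives $D^2\Psi_S(v)[\xi,\xi]\leq(30+1-32)\|\xi\|^2$.
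\end{proof}

\subsection{Applying the KKM lemma}
\label{sec:kkm}

\begin{lemma}
\label{lem:map}
There is a continuous map $\sigma:\Delta_{[m]}\to X_{[m]}$ such that, for every non-empty $S\subseteq[m]$ and every $\lambda\in\Delta_S$,
\begin{equation}
\label{eq:map}
\sigma(\lambda)\in X_S\qquad\text{and}\qquad d_S(\sigma(\lambda))\leq\log\delta+2|S|.
\end{equation}
\end{lemma}
\begin{proof}
On the union of the faces $\Delta_S$ with $|S|<80$, define
\[ \sigma(\lambda)=\Big(p,\;\tfrac34\one+\big(\tfrac14-\delta\big)\frac{\lambda}{\|\lambda\|_\infty}\Big). \]
For $\lambda$ in such a face, the second component $u$ equals $3/4$ outside $S$, and $\|u-\frac34\one\|_1\leq|S|/4<20$. Lemma~\ref{lem:small} and~\eqref{eq:kappa} give $\Psi_S\leq\Phi\leq|S|^2/32+1<64|S|$ at $\sigma(\lambda)$. Some $j\in S$ has $u_j=1-\delta$, so $d_S(\sigma(\lambda))\leq\log\delta$. Thus~\eqref{eq:map} holds on these faces.

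We extend $\sigma$ over the remaining faces in order of increasing dimension. Let $|S|=n\geq80$, and suppose that $\sigma$ is continuous on the relative boundary of $\Delta_S$ and satisfies~\eqref{eq:map} on all proper faces. Put $b=\log\delta+2(n-1)$. On the boundary, $\sigma$ takes values in $X_S$ by Lemma~\ref{lem:star}, and $d_S\circ\sigma\leq b$.

Let $\lambda^0$ be the barycenter of $\Delta_S$. For boundary points $\lambda$ and $t\in[0,1]$, send $\lambda^0+t(\lambda-\lambda^0)$ to $v^0+t(\sigma(\lambda)-v^0)$. Since $X_S$ is star-shaped, this defines a continuous extension $\Delta_S\to X_S$.

Apply Lemma~\ref{lem:deform} to this extension, with $\Omega=\Omega_S$ inside its affine hull, $\Psi=\Psi_S$, $d=d_S$, $a=64n$, and $k=n-1$. Its hypothesis holds by Lemma~\ref{lem:index}, because $b\geq\log\delta$ and $k+3=n+2$. The deformed map agrees with $\sigma$ on the boundary and satisfies~\eqref{eq:map} on $\Delta_S$.
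\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:settle}]
Let $\zeta=\delta\exp(2m)\leq1$, and define the closed sets
\[ Y_j=\{\lambda\in\Delta_{[m]}\;:\;\pi_j(\sigma(\lambda))\leq\zeta^{1/m}\}. \]
If $\lambda\in\Delta_S$, then~\eqref{eq:map} gives $\prod_{j\in S}\pi_j(\sigma(\lambda))\leq\zeta$. Some factor is at most $\zeta^{1/|S|}\leq\zeta^{1/m}$, so $\lambda\in Y_j$ for some $j\in S$. By Theorem~\ref{thm:kkm}, there is a point $\lambda$ in all of the $Y_j$. By~\eqref{eq:phibound}, the point $(s,u)=\sigma(\lambda)\in\Pi$ satisfies
\[ G(s-p)\leq128m,\qquad G(u-\tfrac34\one)\leq128m,\qquad\langle c,s-p\rangle^2\leq128m\delta,\qquad\max_j\pi_j(s,u)\leq\zeta^{1/m}. \]

Such a point exists for every sufficiently small $\delta$. Let $\delta\to0$ and take a limit point in the compact set $\Pi$. It satisfies (i) because the sublevel sets of $G$ are closed, and it clearly satisfies (ii). Every $\pi_j$ vanishes there, which is (iii).
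\end{proof}

This completes the proofs of Theorems~\ref{thm:partition} and~\ref{thm:main}.

\section{Further results}
\label{sec:further}

This section gives three consequences of the main theorems, and two examples that show their limits. We use the following special case of Theorem~\ref{thm:main}, which is the conic form of the Lyapunov-type theorem of~\cite{aw}.

\begin{corollary}
\label{cor:cube}
Let $x_1,\ldots,x_m\in K$ satisfy $\tr_e(x_j)\leq\alpha$, where $0<\alpha\leq1$. Let $p\in[0,1]^m$ satisfy $\sum_jp_jx_j\nsd_Ke$. Then there is a random set $S$ with $\Pr[j\in S]=p_j$ such that, with probability one, $|S|\leq\lceil\sum_jp_j\rceil$ and $|\sum_{j\in S}x_j-\sum_jp_jx_j|_e\leq C\sqrt{\alpha}$.
\end{corollary}
\begin{proof}
Let $k=\lceil\sum_{j\leq m}p_j\rceil$. Append $x_{m+1}=0$ and $p_{m+1}=k-\sum_{j\leq m}p_j$, and use the uniform matroid of rank $k$ on $[m+1]$.
\end{proof}

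\subsection{Sparsifiers with prescribed weights}

Saunderson~\cite{saunderson} asks whether importance sampling gives sparsifiers in general cones, up to logarithmic factors. The next result shows that, if the choices are allowed to be dependent, sampling by traces succeeds with certainty and with no logarithmic loss.

\begin{corollary}
\label{cor:sparse}
Let $x_1,\ldots,x_m\in K\setminus\{0\}$ sum to $e$, let $0<\epsilon<1$, and let $p\in[0,1]^m$ satisfy $p_j\geq\min\{1,C^2\tr_e(x_j)/\epsilon^2\}$ for all $j$. Then there is a random set $S$ with $\Pr[j\in S]=p_j$ such that, with probability one, $|S|\leq\lceil\sum_jp_j\rceil$ and
\[ (1-\epsilon)e\nsd_K\sum_{j\in S}p_j^{-1}x_j\nsd_K(1+\epsilon)e. \]
\end{corollary}
\begin{proof}
Keep every index with $p_j=1$. For the other indices, apply Corollary~\ref{cor:cube} to the vectors $x_j/p_j$, whose traces are at most $\epsilon^2/C^2$.
\end{proof}

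The traces sum to $\nu$, so the smallest allowed $p$ gives $|S|\leq\lceil C^2\nu/\epsilon^2\rceil$. This recovers the known order of the size of weighted sparsifiers. If every trace is $O(\nu/m)$, we may take $p$ to be constant. The sparsifier then has $O(\nu/\epsilon^2)$ terms, all with the same weight.

\subsection{Dual cones}

Theorem~\ref{thm:partition} applies equally to the dual cone $K^*$. This gives a partition theorem for linear functionals that are non-negative on $K$.

\begin{corollary}
\label{cor:dual}
Let $y_1,\ldots,y_m\in K^*$ satisfy $\sum_j\langle y_j,x\rangle=\tr_e(x)$ for all $x$. If $\langle y_j,e\rangle\leq\alpha\leq1/2$ for all $j$, then there is a set $S\subseteq[m]$ such that
\[ \Big|\sum_{j\in S}\langle y_j,x\rangle-\tfrac12\tr_e(x)\Big|\leq C\sqrt{\alpha}\,\tr_e(x)\qquad\text{for all $x\in K$}. \]
\end{corollary}
\begin{proof}
The function $\phi_*(y)=\sup_x\{-\langle y,x\rangle-\phi(x)\}$ is a $\nu$-logarithmically homogeneous self-concordant barrier for $K^*$~\cite[Theorem 2.4.4]{nn}. The point $e^*=-\nabla\phi(e)=\sum_jy_j$ lies in $\interior(K^*)$, and $\nabla\phi_*(e^*)=-e$. The trace of $y_j$ at $e^*$ is therefore $\langle y_j,e\rangle$. Apply Theorem~\ref{thm:partition} to $K^*$ with $r=2$.
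\end{proof}

When $K$ is a hyperbolicity cone, this is a dual form of Br\"and\'en's theorem. His theorem does not apply to it directly, because $K^*$ need not be a hyperbolicity cone.

\subsection{Integer solutions of covering conic programs}

Let $a_1,\ldots,a_m,c\in K$ and $b\in\RR_+^m$. The covering conic program of~\cite{saunderson} minimizes $\langle b,y\rangle$ over $y\geq0$ subject to $\sum_jy_ja_j\psd_Kc$. When the $a_j$ have small traces, requiring $y$ to be integral costs little.

\begin{corollary}
Let $y$ be feasible, and suppose that $e=\sum_jy_ja_j\in\interior(K)$. If $\tr_e(a_j)\leq\epsilon^2/C^2$ for all $j$, where $0<\epsilon<1$, then there is a feasible $\hat y\in\ZZ^m$ with $\langle b,\hat y\rangle\leq\langle b,y\rangle/(1-\epsilon)$.
\end{corollary}
\begin{proof}
Put $y'=y/(1-\epsilon)$ and $e'=e/(1-\epsilon)$, so that $\tr_{e'}(a_j)\leq\epsilon^2/C^2$. Apply Corollary~\ref{cor:cube} at $e'$ with $p=y'-\lfloor y'\rfloor$, and let $\hat y=\lfloor y'\rfloor+\one_S$. With probability one, $\sum_j\hat y_ja_j\psd_K(1-\epsilon)e'=e\psd_Kc$. The expectation of $\hat y$ is $y'$, so some feasible outcome has cost at most $\langle b,y'\rangle$.
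\end{proof}

\subsection{Examples: epigraphs of the $\ell_2$ and $\ell_1$ norms}
\label{sec:examples}

A partition into two parts corresponds to signs $s\in\{-1,1\}^m$, and each part differs from $e/2$ by $\pm\frac12\sum_js_jx_j$. If $K$ is the epigraph of a norm $N$ and $e=(0,\tau)$, then $|(y,t)|_e=(N(y)+|t|)/\tau$.

\paragraph{The order $\sqrt{\alpha}$ is optimal:} Take the Lorentz cone with the barrier $-\log(t^2-\|y\|^2)$. Let $m\geq2$, let the unit vectors $a_1,\ldots,a_m$ be the vertices of a regular simplex centered at the origin, and put $x_j=(a_j,1)/m$. Then $e=(0,1)$, and each trace equals $\alpha=2/m$. Since $\langle a_i,a_j\rangle=-1/(m-1)$ for $i\neq j$, any signs with mean $\bar s$ satisfy
\[ \Big|\sum_js_jx_j\Big|_e=\sqrt{\frac{1-\bar s^2}{m-1}}+|\bar s|\geq\frac{1}{\sqrt{m-1}}>\sqrt{\alpha/2}. \]

\paragraph{Small norms are not enough:} For $d\times d$ positive semidefinite matrices that sum to $I$ and have operator norm at most $\eta$, random signs give an error of $O(\sqrt{\eta\log(2d)})$. No such bound holds for general cones. Take the epigraph of the $\ell_1$ norm on $\RR^n$, which has a barrier with parameter $O(n)$~\cite{nn}. For $j\in[n]$, put $x_j=(\one_j,1)/n$ and $x_{n+j}=(-\one/n,1)/n$. Then $e=(0,2)$, and every term has norm $1/n$. If the first $n$ signs have mean $a$ and the last $n$ have mean $b$, then
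\[ \Big|\sum_js_jx_j\Big|_e=\frac{1-ab+|a+b|}{2}\geq\frac12. \]

\section{Discussion}
\label{sec:discussion}

This paper shows that the Kadison--Singer theorem is a property of self-concordant barriers. Apart from convexity, smoothness, and blow-up at the boundary, the proof uses only the two facts in Lemma~\ref{lem:barrier}. Specializing to $-\log\det$ gives a topological proof of Weaver's conjecture. Several questions remain open.

\paragraph{Algorithms:} The map in Lemma~\ref{lem:map} is built on exponentially many faces, so the proof does not give an efficient algorithm. Polynomial-time algorithms are known for matrices~\cite{ej,kathuria2,jss}. We do not know whether the partition in Theorem~\ref{thm:partition} can be found in polynomial time from an oracle for the barrier and its derivatives.

\paragraph{Variance bounds:} By analogy with~\cite{kls}, one might hope for signs such that $|\sum_js_jx_j|_e$ is at most a constant times $|\sum_j\tr_e(x_j)x_j|_e^{1/2}$. When $\sum_jx_j\nsd_Ke$ and the traces are all comparable, this follows by rescaling $e$ in Lemma~\ref{lem:iterate}. Our argument counts heavy indices without regard to their size, and it does not give this bound in general.

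\paragraph{Constants:} The constant $C$ obtained here is far larger than the one in Theorem~\ref{thm:mss}. We do not know whether any cone requires a larger constant than the positive semidefinite cone does.

\end{document}
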